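\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}

\title{The repulsion between eigenvalues of randomly perturbed matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A small random perturbation separates the eigenvalues of any matrix. Previous work established this with polynomial losses in the dimension and in the size of the noise. We give the sharp form of this regularization for $A+\delta G$, where $A$ is an arbitrary $N\times N$ matrix and $G$ is a complex Ginibre matrix. We prove:
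\begin{enumerate}
\item[(i)] domination of all eigenvalue correlation functions by those of the infinite Ginibre process; in particular the eigenvalue density never exceeds $N/(\pi\delta^2)$;
\item[(ii)] the bound $N^3r^4/(4\delta^4)$, with optimal constant, for the probability that two eigenvalues lie within distance $r$;
\item[(iii)] a comparison of linear statistics, which extends Kostlan's theorem to every $A$ as an inequality;
\item[(iv)] the density and gap bounds, up to absolute constants, for a class of non-Gaussian complex perturbations, which may have heavy tails or dependent entries;
\item[(v)] the gap bound $CN^2r^2/\delta^2$, of optimal order, when $A$ and $G$ are real.
\end{enumerate}
These estimates hold in every dimension and require no assumption on the norm or the spectrum of $A$.
\end{abstract}

\noindent{\it Keywords}: Nonnormal matrices, deformed Ginibre ensemble, Wegner estimate, Minami estimate, eigenvalue gaps, smoothed analysis.

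\tableofcontents

\section{Introduction}

\subsection{The deformed Ginibre ensemble.}
Let $A$ be a deterministic complex $N\times N$ matrix and let $\delta>0$. Our main object is
\begin{equation}\label{eqn:model}
M=A+\delta G,\qquad \kappa=\frac{N}{\delta^2},
\end{equation}
where the entries of $G$ are independent standard complex Gaussians divided by $\sqrt N$, so that $\E|G_{ij}|^2=1/N$. The eigenvalues $\la_1,\dots,\la_N$ of $M$ have correlation functions $\rho_k$, defined by
$$
\E\sum_{i_1,\dots,i_k\ {\rm distinct}}F(\la_{i_1},\dots,\la_{i_k})=\int_{\C^k}F\rho_k\,\rd m^{\otimes k},
$$
with $m$ the Lebesgue measure. We also write $\gap(M)=\min_{i\neq j}|\la_i-\la_j|$.

The infinite Ginibre process with intensity $\kappa/\pi$ has correlation functions
\begin{equation}\label{eqn:kernel}
D_k(z_1,\dots,z_k)=\det\big(K(z_i,z_j)\big)_{i,j=1}^k,\qquad
K(z,w)=\frac{\kappa}{\pi}\,e^{\kappa(z\bar w-|z|^2/2-|w|^2/2)}.
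\end{equation}
For $A=0$, the $\rho_k$ are given by the same formula with the series of $e^{\kappa z\bar w}$ cut after $N$ terms \cite{Gin}. For general $A$ no such determinantal structure is available.

\subsection{Wegner and Minami estimates.}
Upper bounds on $\rho_1$ and $\rho_2$ that hold on arbitrarily small scales are known as Wegner and Minami estimates \cite{Weg,Min}. For Hermitian matrices they rest on monotonicity and interlacing of eigenvalues, and nonnormal matrices have neither property. Two basic questions about (\ref{eqn:model}) have, to our knowledge, remained open.

The first is whether $\rho_1\leq C\kappa$ for every $A$. The macroscopic analogue is true: Belinschi, Yin and Zhong \cite{BYZ} proved that adding a free circular element of variance $\delta^2$ to any operator gives a Brown measure with density at most $1/(\pi\delta^2)$. In finite dimension, the bound on eigenvalue condition numbers by Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS} implies $\rho_1\leq N\kappa/\pi$, which loses a factor $N$. The closest result is due to Erd\H{o}s and Ji \cite{EJ}. For bounded $A$, fixed $\delta$ and complex noise with independent entries of bounded density, they show that a disk $D$ in the bulk contains on average at most $N^{o(1)}(Nm(D))^{1-o(1)}$ eigenvalues. This does not bound the density, even for Gaussian noise.

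The second question is how small $\gap(M)$ can be. It arises in numerical linear algebra. Banks, Garza-Vargas, Kulkarni and Srivastava \cite{BGKS} diagonalize a contraction $A$ in nearly matrix multiplication time by first adding $\delta G$, and their analysis needs a lower bound on the gap (see \cite[Section 3.1]{Simons} and \cite{Col} for the deterministic version). They prove that $\gap(M)\geq\delta^4N^{-5}$ with high probability. The best tail bound we know, also from \cite{BGKS}, is of order $N^4r^2/\delta^4$ up to an exponentially small term, and it gives gaps of order $\delta^2N^{-2}$. For real perturbations, polynomial bounds with non-optimal exponents were obtained in \cite{BGKS2,JSS}. In contrast, for $A=0$ the gap has order $\delta N^{-3/4}$ \cite{SJ}.

All these finite-dimensional bounds pass through the small singular values of $M-z$. Universality theorems such as \cite{MO} identify the limit of $\rho_k$ under regularity assumptions, but they do not give bounds for every $A$.

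\subsection{Main results.}
Our first theorem says that no choice of $A$ can crowd the eigenvalues more than in the Ginibre bulk. We set $\rho_0=D_0=1$.

\begin{theorem}[Domination of the correlation functions]\label{thm:dom}
For any $N$, $A$, $\delta$, any $1\leq k\leq N$ and distinct $z_1,\dots,z_k\in\C$,
\begin{equation}\label{eqn:dom}
\frac{\rho_k(z_1,\dots,z_k)}{D_k(z_1,\dots,z_k)}\leq\frac{\rho_{k-1}(z_1,\dots,z_{k-1})}{D_{k-1}(z_1,\dots,z_{k-1})}\leq 1.
\end{equation}
In particular,
$$
\rho_1(z)\leq\frac{N}{\pi\delta^2},\qquad \rho_2(z,w)\leq\rho_1(z)\,\frac{\kappa}{\pi}\big(1-e^{-\kappa|z-w|^2}\big).
$$
\end{theorem}

\noindent The bound on $\rho_1$ is an equality for $A=0$ and $z=0$. No $D_k$ can be replaced by a smaller function, as one sees by taking $A=0$ and $N\to\infty$ at fixed $\kappa$. Because the bound on $\rho_2$ contains the factor $\rho_1(z)$, it can be integrated over the whole plane. This answers the second question.

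\begin{corollary}[The smallest gap]\label{cor:gap}
For any $N\geq2$, $A$, $\delta$ and $r>0$,
\begin{equation}\label{eqn:gap}
\P\big(\gap(A+\delta G)\leq r\big)\leq\frac{N^3r^4}{4\delta^4}.
\end{equation}
The constant $1/4$ is optimal: for $A=0$ and $r=x\delta N^{-3/4}$ with fixed $0<x<1$, the lower limit of the left hand side as $N\to\infty$ is at least $\frac{x^4}{4}(1-\frac{x^4}{2})$.
\end{corollary}

The comparison extends to linear statistics. We regard $K$ as an orthogonal projection of $L^2(m)$ and $f$ as a multiplication operator.

\begin{theorem}[Linear statistics]\label{thm:lin}
Let $f:\C\to\R$ be bounded, measurable and compactly supported. For any $N$, $A$ and $\delta$,
\begin{align*}
\E\prod_{i=1}^N(1+f(\la_i))&\leq\det(1+KfK)\qquad\text{if } f\geq0,\\
\E\prod_{i=1}^N(1+f(\la_i))&\geq\det(1+KfK)\qquad\text{if } -1\leq f\leq0.
\end{align*}
\end{theorem}

\noindent Let $n(D)$ be the number of eigenvalues in a disk $D$ of radius $r$, and let $\gamma_j$ be a Gamma variable with parameter $j$. The nonzero eigenvalues of $K\mathbf{1}_DK$ are $p_j=\P(\gamma_j\leq\kappa r^2)$, $j\geq 1$. Hence
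\begin{equation}\label{eqn:kostlan}
\P(n(D)=0)\geq\prod_{j\geq1}(1-p_j),\qquad \E\, t^{n(D)}\leq\prod_{j\geq1}\big(1+(t-1)p_j\big)\quad(t\geq1).
\end{equation}
For $A=0$ and $D$ centered at the origin, Kostlan's theorem \cite{Kos} gives both formulas as equalities, with the products stopped at $j=N$.

Gaussianity is needed only for the sharp constants. Recall that a function on a complex vector space is plurisubharmonic if it is upper semicontinuous and subharmonic (or identically $-\infty$) on every complex line.

\begin{theorem}[Non-Gaussian complex perturbations]\label{thm:psh}
Let $\kappa>0$ and let $M$ have density $\exp(\varphi(M)-\kappa\Tr MM^*)$ on $\C^{N\times N}$, where $\varphi$ is plurisubharmonic. Then $\rho_1\leq6\kappa/\pi$, and for $2\leq k\leq N$,
\begin{equation}\label{eqn:psh}
\rho_k(z_1,\dots,z_k)\leq\frac{17\kappa}{\pi}\,\rho_{k-1}(z_1,\dots,z_{k-1})\prod_{j<k}\min\big(1,\kappa|z_k-z_j|^2\big).
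\end{equation}
Consequently $\P(\gap(M)\leq r)\leq\frac{17}{4}N\kappa^2r^4$.
\end{theorem}

\noindent For example, take $M=A+\delta N^{-1/2}(\xi_{ij})$, where the $\xi_{ij}$ are independent with densities $e^{-v_{ij}}$, $v_{ij}\in C^2(\C)$ and $\partial\bar\partial v_{ij}\leq L$. The hypothesis then holds with $\kappa=LN/\delta^2$. This includes the densities proportional to $(1+|x|^2)^{-\alpha}$ with $\alpha>1$, for which $L=\alpha$. The class does not contain all the bounded densities allowed in \cite{EJ}.

Finally, real matrices have a weaker repulsion near the real axis, and the worst case changes.

\begin{theorem}[The smallest gap for real perturbations]\label{thm:real}
There are absolute constants $c,C>0$ with the following property. Let $G$ have independent centered real Gaussian entries of variance $1/N$. For any $N\geq2$ and $\delta,r>0$,
$$
c\min\Big(1,\frac{N^2r^2}{\delta^2}\Big)\leq\sup_{A\in\R^{N\times N}}\P\big(\gap(A+\delta G)\leq r\big)\leq C\,\frac{N^2r^2}{\delta^2}.
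$$
\end{theorem}

\noindent The worst-case gap therefore has order $\delta N^{-3/4}$ over $\C$ and $\delta N^{-1}$ over $\R$. The real lower bound uses matrices with $\|A\|/\delta$ large, so a better estimate may hold when this ratio is bounded. We prove neither such a refinement nor a Wegner estimate in the real case.

\subsection{About the proofs.}
The starting point is the classical Schur decomposition, as in the work of Bourgade and Dubach \cite{BD}, which builds on Chalker and Mehlig \cite{CM}. One passes to the Schur form $U(\Lambda+T)U^*$, freezes some of its variables, and finds that the others have an explicit law. In \cite{BD} the diagonal $\Lambda$ is frozen and the Gaussian entries of $T$ yield the eigenvector overlaps. Here we freeze $U$ and $T$ and study $\Lambda$. For $A\neq0$ the law of $U$ is complicated, but we never need it.

Section \ref{sec:quenched} shows that the quenched eigenvalues form a Coulomb gas in which each particle has its own potential. In the Gaussian case its density is $|\Psi|^2$ times a Gaussian weight, where $\Psi$ is entire and vanishes when two particles meet. If $\Psi$ were antisymmetric, the bound $\rho_1\leq\kappa/\pi$ would be the Pauli principle in the lowest Landau level. Our $\Psi$ has no symmetry, but Lemma \ref{lem:exclusion} shows that vanishing on the diagonals is enough. Section \ref{sec:gauss} derives all the Gaussian results from this lemma. Density bounds for related wave functions, on larger scales, are the subject of \cite{LRY}.

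Section \ref{sec:psh} replaces the Hilbert space argument by a dilation of the particles in a disk. The use of subharmonicity to separate the particles of a Coulomb gas appears in the work of Ameur \cite{Ame} and Thoma \cite{Tho}. In particular, \cite{Tho} proves correlation bounds of the same shape as (\ref{eqn:psh}) for Coulomb gases in an external potential.

Section \ref{sec:real} treats real matrices through the partial real Schur decomposition of Edelman \cite{Ede}. We freeze everything except one $2\times2$ block, and compare nearly degenerate blocks with blocks that have well separated non-real eigenvalues.

\subsection{Notations and conventions.}
We write $\Delta(\la)=\prod_{i<j}(\la_i-\la_j)$, $|\la|^2=\sum_i|\la_i|^2$ and $\mu(\rd z)=\pi^{-1}e^{-|z|^2}m(\rd z)$. Multiplying $M$ by $\sqrt\kappa$, we assume $\kappa=1$ in Sections \ref{sec:quenched} to \ref{sec:psh}. Pointwise statements about $\rho_k$ refer to the version (\ref{eqn:average}). The letters $c,C$ denote positive absolute constants, whose values may change.

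\section{The quenched eigenvalues}\label{sec:quenched}

In this section we compute the law of the eigenvalues given the rest of the Schur form. We then reduce bounds on $\rho_k$ to bounds on one-point functions.

\subsection{Conditioning on the Schur basis.}
We use the classical Jacobian of the Schur decomposition \cite[Section 6.3]{HKPV}. There is $c_N>0$ such that, for every measurable $F\geq0$ on $\C^{N\times N}$,
\begin{equation}\label{eqn:schur}
\int F(M)\,\rd M=c_N\int F\big(U(\Lambda+T)U^*\big)\,|\Delta(\la)|^2\,\rd\la\,\rd T\,\rd U.
\end{equation}
Here $\Lambda=\diag(\la)$ with $\la\in\C^N$, $T$ is strictly upper triangular, $\rd U$ is the Haar measure on the unitary group, and the other measures are Lebesgue.

Let $\mathcal P_n$ be the class of integrable functions on $\C^n$ of the form
$$
p(\la)=|\Delta(\la)|^2e^{\phi(\la)-|\la|^2},\qquad \phi\ \text{plurisubharmonic}.
$$

\begin{proposition}\label{prop:quenched}
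Let $M$ be as in Theorem \ref{thm:psh}. It can be realized as $U(\Lambda+T)U^*$ in such a way that, almost surely, the conditional density $p$ of $\la$ given $(U,T)$ belongs to $\mathcal P_N$. For the model (\ref{eqn:model}),
\begin{equation}\label{eqn:quenched}
p(\la)\ \propto\ |\Delta(\la)|^2\prod_{i=1}^Ne^{-|\la_i-a_i|^2},\qquad a_i=(U^*AU)_{ii}.
\end{equation}
\end{proposition}

\begin{proof}
Give $(\la,T,U)$ the density $c_N|\Delta(\la)|^2f(U(\Lambda+T)U^*)$, where $f$ is the density of $M$. By (\ref{eqn:schur}), $U(\Lambda+T)U^*$ has the law of $M$. Its squared Hilbert--Schmidt norm is $|\la|^2+\Tr TT^*$. The map $\la\mapsto U(\Lambda+T)U^*$ is complex affine, so its composition with $\varphi$ is plurisubharmonic. This proves the first claim. For (\ref{eqn:model}), $-\log f$ equals $\sum_{i,j}|(\Lambda+T-U^*AU)_{ij}|^2$ up to a constant, and only the diagonal terms depend on $\la$.
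\end{proof}

\subsection{Conditioning on eigenvalues.}
The density $p$ is not symmetric, so we keep track of labels. Let $p\geq0$ be a function on $\C^n$, let $z_1,\dots,z_k\in\C$, and let $I=(i_1,\dots,i_k)$ be distinct indices. We denote by $p_I$ the function of the other $n-k$ coordinates obtained by setting $\la_{i_j}=z_j$, and we define
$$
\rho_k^p(z_1,\dots,z_k)=\sum_I\int p_I.
$$
The correlation functions of $M$ are averages over $(U,T)$:
\begin{equation}\label{eqn:average}
\rho_k=\E\,\rho_k^p.
\end{equation}
Now freeze only $z_1,\dots,z_{k-1}$. Summing over tuples $I$ of length $k-1$, we have
\begin{equation}\label{eqn:reduce}
\rho^p_{k-1}(z_1,\dots,z_{k-1})=\sum_I\int p_I,\qquad
\rho^p_{k}(z_1,\dots,z_{k-1},w)=\sum_I\rho_1^{p_I}(w).
\end{equation}
Thus a bound $\rho_1^{p_I}(w)\leq B\int p_I$, with $B$ independent of $I$, $U$ and $T$, implies $\rho_k\leq B\rho_{k-1}$ at these points. For $p\in\mathcal P_N$, and with $\xi$ denoting the free coordinates,
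\begin{equation}\label{eqn:pI}
p_I(\xi)=|\Delta(\xi)|^2\prod_l|q(\xi_l)|^2\;e^{\phi_I(\xi)-|\xi|^2},\qquad q(x)=\prod_{j<k}(x-z_j),
\end{equation}
where $\phi_I$ is plurisubharmonic.

\section{Gaussian perturbations}\label{sec:gauss}

We first prove an exclusion principle for functions that vanish on the diagonals. Theorems \ref{thm:dom} and \ref{thm:lin} correspond to two choices of the Hilbert space.

\subsection{The exclusion principle.}
In the next lemma, all norms are those of tensor powers of $H$.

\begin{lemma}\label{lem:exclusion}
Let $H$ be a Hilbert space of functions on $\C$ with reproducing kernel $K_H$. Let $\Psi$ be a finite sum of products $g_1(\xi_1)\cdots g_n(\xi_n)$ with $g_i\in H$. Assume that $\Psi(\xi)=0$ whenever two coordinates of $\xi$ are equal. Then for every $w\in\C$,
$$
\sum_{i=1}^n\big\|\Psi|_{\xi_i=w}\big\|^2\leq K_H(w,w)\,\|\Psi\|^2.
$$
\end{lemma}

\begin{proof}
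If $K_H(w,w)=0$, both sides vanish. Otherwise let $P_i$ be the orthogonal projection onto $K_H(\cdot,w)$ in the $i$th factor of $H^{\otimes n}$. By the reproducing property,
$$
P_i\Psi=\frac{K_H(\xi_i,w)}{K_H(w,w)}\,\Psi|_{\xi_i=w},\qquad
\|P_i\Psi\|^2=\frac{\|\Psi|_{\xi_i=w}\|^2}{K_H(w,w)}.
$$
For $i\neq j$, $P_iP_j\Psi$ has $\Psi|_{\xi_i=\xi_j=w}=0$ as a factor. The vectors $P_i\Psi$ are therefore orthogonal. Their sum $\Phi$ satisfies
$$
\|\Phi\|^2=\sum_i\|P_i\Psi\|^2=\langle\Phi,\Psi\rangle\leq\|\Phi\|\|\Psi\|.
$$
Hence $\sum_i\|P_i\Psi\|^2\leq\|\Psi\|^2$.
\end{proof}

\subsection{The correlation functions.}
Let $\mathcal F$ be the Fock space of entire functions in $L^2(\mu)$. Evaluation at $w$ is the inner product with $k_w(x)=e^{x\bar w}$.

\begin{proof}[Proof of Theorem \ref{thm:dom}]
Fix $U$, $T$, the points $z_1,\dots,z_{k-1}$ and a tuple $I$. Let $b_1,\dots,b_n$ be the numbers $a_i$ with $i\notin I$. By (\ref{eqn:quenched}), $p_I$ is a constant multiple of $|\Psi(\xi)|^2e^{-|\xi|^2}$, where
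$$
\Psi(\xi)=\Delta(\xi)\prod_{l=1}^nq(\xi_l)\,e^{\bar b_l\xi_l}.
$$
Take $H=\{g\in\mathcal F: g(z_1)=\dots=g(z_{k-1})=0\}$. Expanding $\Delta$ into monomials shows that $\Psi$ satisfies the hypotheses of Lemma \ref{lem:exclusion}. We obtain
$$
\rho_1^{p_I}(w)\leq\frac{e^{-|w|^2}}{\pi}K_H(w,w)\int p_I.
$$
The space $H$ is the orthogonal complement of $k_{z_1},\dots,k_{z_{k-1}}$. So $K_H(w,w)$ is the squared distance from $k_w$ to the span of these vectors, which is a ratio of Gram determinants. These determinants are positive because distinct exponentials are linearly independent. Comparing with (\ref{eqn:kernel}) gives
\begin{equation}\label{eqn:gram}
\frac{e^{-|w|^2}}{\pi}K_H(w,w)=\frac{D_k(z_1,\dots,z_{k-1},w)}{D_{k-1}(z_1,\dots,z_{k-1})}.
\end{equation}
This quantity does not depend on $I$, $U$ or $T$. The first inequality in (\ref{eqn:dom}) now follows from (\ref{eqn:average}) and (\ref{eqn:reduce}), and the second follows by induction on $k$.
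\end{proof}

The distance to a span is at most the distance to the line spanned by any one of its vectors. Hence (\ref{eqn:gram}) also gives, for each $j<k$,
\begin{equation}\label{eqn:onezero}
\rho_k(z_1,\dots,z_k)\leq\rho_{k-1}(z_1,\dots,z_{k-1})\,\frac{1-e^{-|z_k-z_j|^2}}{\pi}\leq\rho_{k-1}(z_1,\dots,z_{k-1})\,\frac{|z_k-z_j|^2}{\pi}.
\end{equation}

\subsection{Proof of Corollary \ref{cor:gap}.}
Let $Z$ be the number of unordered pairs of eigenvalues at distance at most $r$. We have $\int\rho_1=N$ and $\pi^{-1}\int_{|w|\leq r}|w|^2\rd m(w)=r^4/2$. So (\ref{eqn:onezero}) gives $\E Z\leq Nr^4/4$. Undoing the scaling replaces $r^2$ by $\kappa r^2$, which proves (\ref{eqn:gap}).

For the lower bound we use $\P(Z\geq1)\geq\E Z-\frac12\E Z(Z-1)$. Two distinct pairs are either disjoint or share one eigenvalue. Applying (\ref{eqn:onezero}) to the last variable of $\rho_4$ and of $\rho_3$ respectively, we get
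$$
\E Z(Z-1)\leq\frac14\cdot\frac{r^4}{2}\cdot(N-2)\cdot2\,\E Z+\frac{r^4}{2}\cdot2\,\E Z\leq Nr^4\,\E Z.
$$
Now let $A=0$ and $r=xN^{-1/4}$, and fix $0<\eta<1/2$. For $|z|,|w|\leq(1-\eta)\sqrt N$, cutting the series in (\ref{eqn:kernel}) changes $K(z,w)$ by an exponentially small amount in $N$. This follows from the Cauchy--Schwarz inequality and the tail bound for Poisson variables. On this region $\rho_2(z,w)$ thus equals $\pi^{-2}(1-e^{-|z-w|^2})$ up to an exponentially small error. Integrating over $|z|\leq(1-2\eta)\sqrt N$ and $|w-z|\leq r$ gives $\liminf\E Z\geq(1-2\eta)^2x^4/4$. Letting $\eta\to0$ completes the proof. \qed

\subsection{Linear statistics.}
We now change the norm of the Fock space instead of imposing zeros.

\begin{proof}[Proof of Theorem \ref{thm:lin}]
For $0\leq s<1$, let $H_s$ be $\mathcal F$ with the equivalent norm of $L^2((1+sf)\mu)$. Consider the trace class operator on $\mathcal F$ given by
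$$
\mathcal Tg=\int f(w)\,\langle g,k_w\rangle\,k_w\;\mu(\rd w).
$$
Multiplication by $\pi^{-1/2}e^{-|z|^2/2}$ identifies $\mathcal T$ with $KfK$ on the range of $K$. The inner product of $H_s$ is $\langle(1+s\mathcal T)\,\cdot\,,\cdot\rangle$, so $K_{H_s}(w,w)=\langle(1+s\mathcal T)^{-1}k_w,k_w\rangle$. Therefore
\begin{equation}\label{eqn:logdet}
\int f(w)K_{H_s}(w,w)\,\mu(\rd w)=\Tr\big((1+s\mathcal T)^{-1}\mathcal T\big)=\frac{\rd}{\rd s}\log\det(1+s\mathcal T).
\end{equation}
Fix $(U,T)$, let $\Psi(\la)=\Delta(\la)\prod_ie^{\bar a_i\la_i}$, and let $F(s)$ be its squared norm in $H_s^{\otimes N}$. By (\ref{eqn:quenched}), $F(s)/F(0)$ is the conditional expectation of $\prod_i(1+sf(\la_i))$. Differentiating the product gives
$$
F'(s)=\int f(w)\sum_i\big\|\Psi|_{\la_i=w}\big\|^2_{H_s^{\otimes(N-1)}}\,\mu(\rd w).
$$
By Lemma \ref{lem:exclusion}, $F'/F$ is at most (\ref{eqn:logdet}) if $f\geq0$, and at least (\ref{eqn:logdet}) if $f\leq0$. Integrate from $0$ to $s$, let $s\to1$, and average over $(U,T)$.
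\end{proof}

To obtain (\ref{eqn:kostlan}), shift $A$ by a scalar so that $D$ is centered at $0$. For $f=\mathbf 1_D$, the monomial $x^{j-1}$ is then an eigenvector of $\mathcal T$ with eigenvalue $p_j$.

\section{Non-Gaussian perturbations}\label{sec:psh}

For a general $p\in\mathcal P_n$ we no longer have a wave function. We use instead two facts about a function $u\geq0$ on $\C$ whose logarithm is subharmonic: its means over concentric circles increase with the radius, and they are at least its value at the center.

\subsection{The quenched density.}
The class $\mathcal P_n$ is invariant under a simultaneous translation of all coordinates, since this adds a real affine function to $\phi$. As a function of one coordinate, $p\in\mathcal P_n$ has the form $u(x)e^{-|x|^2}$ with $\log u$ subharmonic. Hence
\begin{equation}\label{eqn:submean}
\pi(1-e^{-R^2})\,p|_{\la_i=z}\leq\int_{|\la_i-z|\leq R}p\,\rd m(\la_i),\qquad 0<R\leq\infty.
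\end{equation}
Taking $R=\infty$ in successive coordinates gives the crude bound
\begin{equation}\label{eqn:crude}
\rho_k^p\leq(n/\pi)^k\int p.
\end{equation}
In particular the functions $p_I$ in (\ref{eqn:pI}) are integrable, and they belong to $\mathcal P_{N-k+1}$. The next proposition removes the factor $n$.

\begin{proposition}\label{prop:density}
For every $n$ and every $p\in\mathcal P_n$, we have $\rho_1^p\leq\frac{6}{\pi}\int p$.
\end{proposition}

\begin{proof}
We may assume that $p$ is a probability density. Let $y=\pi\sup_z\rho_1^p(z)$, which is finite by (\ref{eqn:crude}). Let $\nu$ be the number of coordinates in the closed unit disk, and set $\Sigma=\sum_i|\la_i|^2\mathbf 1_{|\la_i|\leq1}$.

\medskip\noindent{\it First step: dilation of the inner particles.}
Write $p=We^{-|\la|^2}$. Fix a set $S$ of $k$ indices, and let $\la^t$ be obtained from $\la$ by multiplying the coordinates in $S$ by $t\in\C$. The factors of $\Delta$ with both indices in $S$ are homogeneous in $t$. So
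$$
W(\la^t)=|t|^{k(k-1)}u_\la(t),
$$
where $\log u_\la$ is subharmonic or identically $-\infty$. For $\tau>1$, the mean of $W(\la^t)$ over $|t|=\tau$ is therefore at least $\tau^{k(k-1)}$ times its mean over $|t|=1$.

Let $E_S=\{|\la_i|\leq1\text{ for }i\in S,\ |\la_j|>1\text{ for }j\notin S\}$, and put $\tau^2=1+\e$. The set $E_S$ and the quantities $|\la|^2$ and $\Sigma$ are invariant under $\la\mapsto\la^t$ for $|t|=1$. A change of variables gives
\begin{align*}
\P\big(|\la_i|\leq\tau\text{ for }i\in S,\ |\la_j|>1\text{ for }j\notin S\big)
&=\tau^{2k}\int_{E_S}W(\la^\tau)\,e^{-|\la|^2-\e\Sigma}\,\rd\la\\
&\geq(1+\e)^{k(k+1)/2}\int_{E_S}e^{-\e\Sigma}\,p(\la)\,\rd\la.
\end{align*}
The events $E_S$ partition $\C^n$. A configuration belongs to the event on the left for exactly $2^B$ sets $S$, where $B=\#\{i:1<|\la_i|\leq\tau\}$. Summing over $S$, we find
\begin{equation}\label{eqn:dilation}
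\E\Big((1+\e)^{\nu(\nu+1)/2}e^{-\e\Sigma}\Big)\leq\E\,2^B.
\end{equation}

\medskip\noindent{\it Second step: the limit $\e\to0$.}
The annulus $1<|z|\leq\tau$ has area $\pi\e$. Hence $\E B\leq y\e$, and $\E B(B-1)\leq n^2\e^2$ by (\ref{eqn:crude}). Also $2^B\leq1+B+2^nB(B-1)$. The variables $\nu$ and $\Sigma$ are bounded, so comparing the terms of order $\e$ in (\ref{eqn:dilation}) gives $\frac12\E\nu(\nu+1)\leq\E\Sigma+y$. Since $\E\Sigma\leq y/2$, Jensen's inequality yields
$$
\E\nu\,(\E\nu+1)\leq3y.
$$

\medskip\noindent{\it Third step: optimization of the center.}
By (\ref{eqn:submean}), $\E\nu\geq b\pi\rho_1^p(0)$ with $b=1-e^{-1}$. By translation invariance of $\mathcal P_n$, the same argument applies with any center in place of $0$. Taking the supremum over centers gives $by(by+1)\leq3y$. Therefore $y\leq(3-b)/b^2<6$.
\end{proof}

\subsection{The annealed correlation functions.}
It remains to extract the zeros of $q$.

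\begin{proof}[Proof of Theorem \ref{thm:psh}]
The bound on $\rho_1$ follows from Propositions \ref{prop:quenched} and \ref{prop:density}. For (\ref{eqn:psh}) we may translate and assume $z_k=0$. By (\ref{eqn:pI}), as a function of one coordinate $\xi_l=x$, $p_I$ has the form $|q(x)|^2u(x)e^{-|x|^2}$ with $\log u$ subharmonic. The mean of $\log|x-z_j|$ over $|x|=1$ is $\log\max(1,|z_j|)$. Since arithmetic means dominate geometric means,
$$
\frac1{2\pi}\int_0^{2\pi}p_I|_{\xi_l=e^{\ii\theta}}\,\rd\theta\geq e^{-1}u(0)\prod_{j<k}\max(1,|z_j|^2).
$$
On the other hand $p_I|_{\xi_l=0}=u(0)\prod_{j<k}|z_j|^2$. We integrate over the other coordinates, sum over $l$, and apply Proposition \ref{prop:density} to $p_I$:
$$
\rho_1^{p_I}(0)\leq e\prod_{j<k}\min(1,|z_j|^2)\,\sup_x\rho_1^{p_I}(x)\leq\frac{6e}{\pi}\prod_{j<k}\min(1,|z_j|^2)\int p_I.
$$
As $6e<17$, (\ref{eqn:psh}) follows from (\ref{eqn:average}) and (\ref{eqn:reduce}). The gap bound follows by integrating the case $k=2$, as in the proof of (\ref{eqn:gap}).
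\end{proof}

\section{Real perturbations}\label{sec:real}

In this section $A$ is real, and we rescale so that $M-A$ has independent standard real Gaussian entries. The claim of Theorem \ref{thm:real} is then that $\sup_A\P(\gap(M)\leq r)$ has order $\min(1,Nr^2)$.

\subsection{The quenched law of an invariant plane.}
Almost surely the spectrum is simple. The invariant planes $\Pi\subset\R^N$ of $M$ then correspond to pairs of real eigenvalues and to pairs of conjugate eigenvalues. We write the two eigenvalues as $x_\Pi\pm\sqrt{s_\Pi}$ with $x_\Pi,s_\Pi\in\R$. We let $q_\Pi$ be the monic polynomial whose roots are the other $N-2$ eigenvalues.

For $\beta\in\R$ and $b\in\R^2$, define
$$
\Theta(s)=\int_{v\geq0,\ v^2+s\geq0}e^{-2v^2-s}\cosh(2\beta v)\,h(v^2+s)\,\rd v,\qquad
h(u)=\frac1{2\pi}\int_0^{2\pi}e^{2|b|\sqrt u\cos\theta}\,\rd\theta.
$$
The function $h$ is positive and nondecreasing on $[0,\infty)$.

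\begin{proposition}\label{prop:plane}
There is a positive measure $\omega$ on quadruples $(\alpha,\beta,b,q)$, with $\alpha\in\R$ and $q$ a real monic polynomial of degree $N-2$, such that for every measurable $F\geq0$,
\begin{equation}\label{eqn:plane}
\E\sum_\Pi F(x_\Pi,s_\Pi,q_\Pi)=\int\rd\omega\int_{\R^2}F(x,s,q)\,e^{-(x-\alpha)^2}\,\Theta(s)\,\big|q(x+\sqrt s)\,q(x-\sqrt s)\big|\,\rd x\,\rd s.
\end{equation}
\end{proposition}

\begin{proof}
A matrix with a marked invariant plane can be written
$$
M=O\begin{pmatrix}B&R\\0&M'\end{pmatrix}O^{\rm t},
$$
with $O$ orthogonal and $B$ of size $2\times2$. An infinitesimal rotation of the plane by $H\in\R^{(N-2)\times2}$ changes the lower left block by $HB-M'H$. The Jacobian of this parametrization is the absolute determinant of that linear map. It equals $|q(x+\sqrt s)q(x-\sqrt s)|$, where $q$ is the characteristic polynomial of $M'$ and $x\pm\sqrt s$ are the eigenvalues of $B$ (compare \cite{Ede}). By the area formula, the left hand side of (\ref{eqn:plane}) is a constant times the integral, over $O$, $B$, $R$ and $M'$, of the product of $F$, this Jacobian and the density of $M$.

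Freeze $O$, $R$ and $M'$, and write
$$
B=\begin{pmatrix}x+w_1&w_2-v\\w_2+v&x-w_1\end{pmatrix},\qquad\text{so that}\quad s=|w|^2-v^2.
$$
Let $(\alpha,\beta,b)$ be the coordinates $(x,v,w)$ of the upper left block of $O^{\rm t}AO$. As a function of $B$, the density of $M$ is proportional to $e^{-(x-\alpha)^2-(v-\beta)^2-|w-b|^2}$. Summing over the sign of $v$ and integrating over the direction of $w$ gives a multiple of
$$
e^{-(x-\alpha)^2}e^{-v^2-u}\cosh(2\beta v)\,h(u)\,\rd x\,\rd v\,\rd u,\qquad u=|w|^2,\quad v\geq0.
$$
Substituting $u=v^2+s$ and integrating over $v$ produces $\Theta(s)$. All the remaining factors are absorbed in $\omega$.
\end{proof}

For $z=x+\ii y$, set
$$
g(z)=e^{-(x-\alpha)^2}\Theta(-y^2),\qquad f(z)=|y|\,g(z)\,|q(z)|^2,\qquad \mathcal M=\int_\C f\,\rd m.
$$
The substitution $s=-y^2$ turns the part $s<0$ of the inner measure in (\ref{eqn:plane}) into $2f\,\rd m$ on the upper half plane. There are at most $N/2$ conjugate pairs and $f(\bar z)=f(z)$, so
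\begin{equation}\label{eqn:mass}
\int\mathcal M\,\rd\omega\leq N/2.
\end{equation}

\subsection{A mean value inequality.}
The constants in the next two lemmas do not depend on $\alpha$, $\beta$, $b$ or $q$.

\begin{lemma}\label{lem:theta}
We have $\Theta(s)\leq C\,\Theta(s')$ for $|s|,|s'|\leq36$. Moreover,
\begin{equation}\label{eqn:midpoint}
g(z)^2\leq C\,g(z+\zeta)\,g(z-\zeta)\qquad\text{for all } z\in\C\text{ and }|\zeta|\leq2.
\end{equation}
\end{lemma}

\begin{proof}
Let $L=36$ and $\psi(v)=\frac12(v+\sqrt{v^2+8L})$. For $v\geq0$,
$$
\psi(v)\geq v,\qquad\psi'(v)\geq\tfrac12,\qquad 2L\leq\psi(v)^2-v^2\leq4L.
$$
In particular $\psi(v)^2+s'\geq v^2+s$. We substitute $\psi(v)$ for the integration variable in $\Theta(s')$ and use the monotonicity of $\cosh$ and $h$. This gives $\Theta(s')\geq\frac12e^{-10L}\Theta(s)$.

The factor $e^{-(x-\alpha)^2}$ satisfies (\ref{eqn:midpoint}) with $C=e^8$. It remains to show that
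$$
\Theta(-y^2)^2\leq C\,\Theta(-(y+t)^2)\,\Theta(-(y-t)^2)\qquad\text{for } y\geq0,\ |t|\leq2.
$$
For $y\leq4$ this follows from the first claim. For $y>4$, use the formula
$$
\Theta(-y^2)=e^{-y^2}\int_0^\infty e^{-2u}h(u)\,\frac{\cosh\big(2\beta\sqrt{u+y^2}\big)}{2\sqrt{u+y^2}}\,\rd u.
$$
The numerator of the fraction is log-convex in $y$, because $\sqrt{u+y^2}$ is convex and $v\mapsto\log\cosh(2\beta v)$ is convex and nondecreasing on $[0,\infty)$. The denominator grows by a factor at most $3/2$ when $y$ is replaced by $y\pm t$. Finally $e^{-2y^2}\leq e^8e^{-(y+t)^2-(y-t)^2}$. The Cauchy--Schwarz inequality in $u$ concludes the proof.
\end{proof}

\begin{lemma}\label{lem:mean}
Let $\zeta_1,\dots,\zeta_{N-2}$ be the roots of $q$. For every $z=x+\ii y$,
$$
\max(1,|y|)\;g(z)\prod_j\max(1,|z-\zeta_j|)^2\leq C\int_{|w-z|\leq2}f(w)\,\rd m(w).
$$
\end{lemma}

\begin{proof}
Consider means over the circle $|w-z|=\tau$, where $1\leq\tau\leq2$. Pairing antipodal points in (\ref{eqn:midpoint}) shows that the mean of $\log g$ is at least $\log g(z)-C$. The mean of $\log|w-\zeta_j|$ is $\log\max(\tau,|z-\zeta_j|)$. By Jensen's formula,
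$$
\frac1{2\pi}\int_0^{2\pi}\log|y+\tau\sin\theta|\,\rd\theta=
\begin{cases}
\log(\tau/2)&\text{if }|y|\leq\tau,\\
\log\big((|y|+\sqrt{y^2-\tau^2})/2\big)&\text{otherwise},
\end{cases}
$$
which is at least $\log(\max(1,|y|)/2)$. The mean of $f$ is at least the exponential of the mean of $\log f$. It is therefore at least $c$ times the left hand side of the lemma. Integrate over $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:real}.}
For the upper bound we may assume $Nr^2\leq1$. Let $Z_1$ be the number of invariant planes with $|s_\Pi|\leq r^2$. Let $Z_2$ be the number of pairs of eigenvalues $(\la,\zeta)$ with ${\rm Im}\,\la>0$, $\zeta\notin\{\la,\bar\la\}$ and $|\la-\zeta|\leq r$. Suppose that two eigenvalues are within distance $r$. If they are both real or are conjugate, then $Z_1\geq1$. Otherwise $Z_2\geq1$.

\medskip\noindent{\it First step: degenerate planes.}
Fix $y\in\R$ and integrate Lemma \ref{lem:mean} over $x$. Each $w$ is counted for a set of $x$ of length at most $4$, so
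\begin{equation}\label{eqn:line}
\int_\R g(x+\ii y)\,|q(x+\ii y)|^2\,\rd x\leq C\mathcal M.
\end{equation}
For $s=-y^2<0$, the left hand side is exactly the integral over $x$ of the weight in (\ref{eqn:plane}). For $0<s\leq1$, we use $\Theta(s)\leq C\Theta(0)$ and the identity
$$
e^{-(x-\alpha)^2}=e^{s}\,e^{-\frac12(x+\sqrt s-\alpha)^2}\,e^{-\frac12(x-\sqrt s-\alpha)^2}.
$$
By the Cauchy--Schwarz inequality, the integral over $x$ of the weight is at most $C\int_\R g|q|^2\rd x$. This is at most $C\mathcal M$, by (\ref{eqn:line}) with $y=0$. Integrating over $|s|\leq r^2$ and using (\ref{eqn:mass}), we obtain $\E Z_1\leq CNr^2$.

\medskip\noindent{\it Second step: the other close pairs.}
If $|z-\zeta_j|\leq r\leq1$ for some $j$, then $|q(z)|^2\leq r^2\prod_l\max(1,|z-\zeta_l|)^2$. Lemma \ref{lem:mean} then gives $f(z)\leq Cr^2\mathcal M$. By Proposition \ref{prop:plane} and (\ref{eqn:mass}),
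$$
\E Z_2\leq\int\rd\omega\sum_{j=1}^{N-2}\int_{|z-\zeta_j|\leq r}2f\,\rd m\leq CNr^4\int\mathcal M\,\rd\omega\leq CN^2r^4\leq CNr^2.
$$
Together with the first step, this proves the upper bound.

\medskip\noindent{\it Third step: the lower bound.}
By monotonicity in $r$, we may assume $r\leq1$. Take $A=L\diag(1,1,2,2,3,3,\dots)$ and let $L\to\infty$. By the Schur complement formula, the two eigenvalues of $M-jL$ that remain bounded converge to those of the $j$th diagonal $2\times2$ block of the noise. There are $\lfloor N/2\rfloor$ such blocks, and they are independent.

The gap of a block is $2\sqrt{|s|}$, and $s$ has density proportional to $\Theta$ with $\beta=0$ and $b=0$. By Lemma \ref{lem:theta}, this density is bounded below on $[-1,1]$. So each block has gap less than $r$ with probability at least $cr^2$, and
$$
\liminf_{L\to\infty}\P(\gap(M)\leq r)\geq1-(1-cr^2)^{\lfloor N/2\rfloor}\geq c\min(1,Nr^2).
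$$
Replacing $r$ by $r\sqrt N/\delta$ restores the original normalization. \qed

\end{document}
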